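\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\DD}{\mathcal D}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\Loop}{\mathsf L}
\newcommand{\ff}{\mathfrak f}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\tr}{tr}

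\begin{document}

\title[Orbifold Floer cohomology and string topology]
{Chen-Ruan Floer cohomology of cotangent orbifolds and orbifold string topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Chen-Ruan Floer cohomology for almost Stein orbifolds with arbitrary
singularities. For the cotangent bundle of any closed oriented orbifold of dimension
at least two, we prove that it is isomorphic, as a rational algebra, to the string
topology of the orbifold. For symmetric products this was conjectured by Gonz\'alez,
Lupercio, Segovia, Uribe and Xicot\'encatl.
\end{abstract}

\maketitle

\section{Introduction}

Chas and Sullivan \cite{CS} discovered that the homology of the free loop space of a
closed oriented $d$-manifold $Y$ is an algebra, with a product of degree $-d$. This
algebra is a symplectic invariant of the cotangent bundle. By work of Viterbo \cite{Vit},
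Salamon and Weber \cite{SW}, and Abbondandolo and Schwarz \cite{AS06,AS10}, there is an
isomorphism
$$HF^*(T^*Y)\cong H_{d-*}(\LL Y)$$
that carries the pair of pants product to the loop product. Here and below, signs in
Floer theory are twisted by the second Stiefel-Whitney class of the base; see
\cite[Remark 1.2]{Ab11}.

The right hand side has been extended to orbifolds. Lupercio and Uribe \cite{LU} attached
to an orbifold $\GG$ its loop orbifold $\Loop\GG$. The loop product on $H_*(\Loop\GG)$ was
defined by Lupercio, Uribe and Xicot\'encatl \cite{LUX} for global quotients, and by
Behrend, Ginot, Noohi and Xu \cite{BGNX} in general.

Gonz\'alez, Lupercio, Segovia, Uribe and Xicot\'encatl \cite{GLSUX} compared the Chen-Ruan
cohomology \cite{CR} of $T^*\GG$ with the string topology of the constant loops of $\GG$.
They asked for a Chen-Ruan version of Floer homology, and conjectured that for symmetric
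products it would recover the string topology of all loops.

Orbifold Floer theory has since been developed in two settings. Gironella and Zhou
\cite{GZ} treat exact orbifolds with isolated singularities. Mak, Seyfaddini and Smith
\cite{MSS}, and Honda, Krutowski, Tian and Yuan \cite{HKTY}, treat global quotients. The
difficulty in general is that a Floer trajectory inside a singular stratum cannot be made
regular by perturbing the data, and there is no covering manifold on which to break the
symmetry.

We resolve this difficulty for \emph{almost Stein} orbifolds
(Definition \ref{stein}). This class contains the cotangent bundles of all closed
orbifolds.

\begin{theorem}\label{Construction}
Let $X$ be a graded almost Stein orbifold, with a choice of background bundle, and let $k$
be a commutative ring. There is a graded algebra $HF^*_\CR(X;k)$, defined by counting
regular holomorphic curves in smooth manifolds. Before perturbation, the moduli spaces
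involved are bundles of Stiefel manifolds over Floer's moduli spaces in $X$. If $X$ is a
manifold, this algebra is its symplectic cohomology. If $X=[\widetilde X/G]$ with $G$ finite
and $k=\Q$, it is the $G$-invariant part of the sum over $g\in G$ of the $g$-twisted
symplectic cohomologies of $\widetilde X$.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{Main}
For every closed oriented orbifold $\GG$ of dimension $d\geq2$ there is an isomorphism of
graded algebras
$$HF^*_\CR(T^*\GG;\Q)\cong H_{d-*}(\Loop\GG;\Q).$$
\end{theorem}

The orbifold need not be almost complex, effective, or covered by a manifold. Taking
$\GG=[Y^n/S_n]$ proves the conjecture above. The other conjecture of \cite{GLSUX},
on Hilbert schemes, is not addressed here.

The method is to replace an orbifold $M$ by a bundle $\wh M\to M$ of complexified Stiefel
manifolds, whose total space is a smooth Liouville domain. A holomorphic polygon in $M$
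lifts to $\wh M$, uniquely once a frame is chosen at one boundary point
(Theorem \ref{lifting}). We apply this to the diagonal of $X\times X$. It becomes an
immersed Lagrangian in a manifold, whose self-intersections are the twisted sectors. For
$X=T^*\GG$ this Lagrangian is a conormal bundle, and Abouzaid's description of wrapped
Fukaya categories \cite{Ab11,Ab12} applies.

Several ingredients have precedents. Cotangent bundles of approximations to $EG$ are used
for equivariant Floer theory in \cite{KLZ,Caz}. Lifting discs from a quotient is an instance
of Donaldson's Dirichlet problem \cite{Don}, and it underlies Woodward's quasimap theory
\cite{Woo}. Twisted sectors for Lagrangians in orbifolds are studied in \cite{COW}. For
global quotients, the additive form of Theorem \ref{Main} is close to the theorem of
\cite{APS}. We quote the analytic foundations of exact Lagrangian Floer theory on
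manifolds, including clean intersections.

The paper ends with an application to closed characteristics and some examples.

\section{Orbifold string topology}\label{string}

Call a vector bundle on an orbifold \emph{faithful} if every isotropy group acts
faithfully on its fibre. The tangent bundle of an effective orbifold is faithful, and every
compact orbifold has a faithful bundle \cite{Par}.

For a space $B$, let $\Loc(B)$ be the dg category of local systems of complexes of rational
vector spaces. If $B$ is connected, these are the modules over $C_{-*}(\Omega B)$. For a map
$f$ we write $f_!$ for the left adjoint of $f^*$. The stalk of $f_!\EE$ is the chain complex
of the homotopy fibre of $f$, with coefficients in $\EE$. We write $\End^*$ for the
cohomology of an endomorphism complex.

Let $\GG$ be a closed connected oriented orbifold of dimension $d$, with classifying space
$B$. The classifying space of $\Loop\GG$ is $\LL B$ \cite{LUX,Noo}. Let $\Delta$ be the
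diagonal of $B$ and put
$$\DD:=\Delta_!\Q,\qquad \PP:=\Delta^*\DD .$$
The stalk of $\PP$ at $x$ is the Pontryagin algebra $C_{-*}(\Omega_xB)$, and
$H_*(B;\PP)=H_*(\LL B)$.

If $E$ is faithful, then $x\mapsto\mathrm{id}_{E_x}$ embeds $\GG$ in the bundle
$\Hom(p_1^*E,p_2^*E)$ over $\GG\times\GG$. The collapse map and the Thom isomorphisms give
a Gysin map
$$\Delta^!\colon H_*(B\times B;\EE)\longrightarrow H_{*-d}(B;\Delta^*\EE),$$
natural in $\EE\in\Loc(B\times B)$. The loop product of \cite{BGNX} is obtained by applying
$\Delta^!$ to a cross product, with $\EE=\PP\boxtimes\PP$, and then multiplying in $\PP$.
It is graded commutative, and for global quotients it recovers the algebra of \cite{LUX}.
We denote the resulting algebra by $\HH^*:=H_{d-*}(\Loop\GG;\Q)$. Notice that
\begin{equation}\label{vanish}
\HH^j=0\qquad\text{for } j>d .
\end{equation}

The following extends a description that is familiar for manifolds \cite{CJ}; compare
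\cite{ABU} for global quotients.

\begin{lemma}\label{hochschild}
There is an isomorphism of graded algebras $\End^*(\DD)\cong\HH^*$.
\end{lemma}

\begin{proof}
Regard $\DD$ as the family, parametrized by $x\in B$, of the local systems $x_!\Q$ on $B$.
The endomorphism algebra of $x_!\Q$ is $\PP_x$. Hence $\End^*(\DD)=H^*(B;\PP)$, with the
product given by the cup product and the multiplication of $\PP$.

Cap product with the orbifold fundamental class $[\GG]\in H_d(B;\Q)$ is an isomorphism
$H^*(B;\EE)\to H_{d-*}(B;\EE)$ for every $\EE$. Indeed, a Mayer-Vietoris argument with
compact supports reduces this to a chart $[\R^d/G]$. There it says that rational invariants
and coinvariants of $G$ agree.

Since $\Delta^!$ is natural in the coefficients, it commutes with cap products. It sends
$[\GG]\times[\GG]$ to $[\GG]$. Therefore, with the usual Koszul signs,
$$\Delta^!\big((\alpha\times\alpha')\cap([\GG]\times[\GG])\big)=(\alpha\cup\alpha')\cap[\GG].$$
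So Poincar\'e duality carries the product of $H^*(B;\PP)$ to the loop product.
\end{proof}

\section{Stiefel bundles}\label{stiefel}

\begin{definition}\label{stein}
An \emph{almost Stein orbifold} is an almost complex orbifold $(M,J)$ with a proper function
$\phi\geq0$, whose critical set is compact, such that $J$ is tamed by $\omega=d\lambda$, where
$$\lambda:=-d\phi\circ J .$$
A \emph{grading} is a trivialization of $\det_\C TM$. A \emph{background bundle} is an
oriented real vector bundle $\beta$ on $M$.
\end{definition}

We fix a level $\ell$ above the critical values, and work in $\{\phi\leq\ell\}$, which we
still call $M$. The Liouville field $Z$ satisfies $d\phi(Z)=\omega(Z,JZ)$, so $M$ is a
Liouville domain.

The cotangent bundle of a closed Riemannian orbifold is almost Stein. Take $\phi=|p|^2/2$
and the almost complex structure of the Levi-Civita connection; then $\lambda=p\,dq$.

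A \emph{brane} is a proper representable Lagrangian immersion $\iota\colon K\to M$ of an
oriented orbifold, with a grading and a spin structure on $TK\oplus\iota^*\beta$, such that
\begin{equation}\label{exact}
\iota^*\lambda=d(\kappa\circ\iota)
\end{equation}
for a function $\kappa$ \emph{on $M$} that is constant near $\partial M$. Hamiltonian
isotopies that are linear near the boundary preserve this condition.

Let $E$ be an oriented Euclidean bundle of rank $r$ on $M$, with a metric connection
$\nabla$, and let $N\geq r+2$. Consider
$$M_\C:=\{(x,A)\ :\ A\in\Hom(E_x,\R^N)\otimes\C,\ A^tA=1\}\ \xrightarrow{\ \pi\ }\ M .$$
Here $A^t$ is the transpose, without conjugation. Let $C\subset M_\C$ be the locus where $A$
is real. The fibre of $C$ is the Stiefel manifold $V=SO(N)/SO(N-r)$, which is
$(N-r-1)$-connected. The fibre of $M_\C$ is its complexification. If $E$ is faithful then
$M_\C$ is a manifold, because every $A$ is injective.

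Define $\wh J$ on $M_\C$ to be $J$ on horizontal vectors and $i$ on vertical vectors. For
$\epsilon>0$ put
$$\Phi:=\phi\circ\pi+\epsilon\log\frac{|A|^2}{r},\qquad
\wh\lambda:=-d\Phi\circ\wh J,\qquad \wh M:=\{\Phi\leq\ell\}.$$

\begin{lemma}\label{convex}
For small $\epsilon$, the form $d\wh\lambda$ tames $\wh J$. The set $\wh M$ is compact and
deformation retracts onto $C$. The critical points of $\Phi$ are the points of $C$ over
critical points of $\phi$. On $C$ we have $\Phi=\phi\circ\pi$ and
$\wh\lambda|_C=\pi^*\lambda$.
\end{lemma}

\begin{proof}
Write $A=A_1+iA_2$. The equation $A^tA=1$ says that $A_1^tA_1=1+A_2^tA_2$ and that
$A_2^tA_1$ is skew. In particular $|A|^2=r+2|A_2|^2$, so $\wh M$ is compact.

The matrix $\eta=A_2A_1^t-A_1A_2^t$ is skew, so $i\eta A$ is tangent to the fibre. The
derivative of $|A|^2$ in this direction is
$$2|\eta|^2=4\tr(A_1^tA_1A_2^tA_2)+4|A_2^tA_1|^2\geq4|A_2|^2 .$$
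Thus the only fibrewise critical points of $|A|^2$ are its minima, which form $C$. As
$|A|^2$ is constant in horizontal directions, this gives the critical points and the
retraction.

Using the real inner product, we have
$$\wh\lambda=\pi^*\lambda+\epsilon\vartheta,\qquad
\vartheta=\frac{2\langle iA,\nabla A\rangle}{|A|^2}.$$
The form $\vartheta$ vanishes on $C$. Let $v$ be a tangent vector, $w=d\pi(v)$ and
$a=\nabla_vA$. Let $a^\perp$ be the component of $a$ orthogonal to $\C A$, and let $F$ be the
curvature of $\Hom(E,\C^N)$. Differentiating gives
$$d\vartheta(v,\wh Jv)=\frac{4|a^\perp|^2}{|A|^2}
+\frac{2\langle iA,F(w,Jw)A\rangle}{|A|^2}.$$
The last term is bounded by a constant times $\omega(w,Jw)$, uniformly in $A$. No nonzero
multiple of $A$ is tangent to $\{A^tA=1\}$, so $a^\perp=0$ implies $a=0$. Hence
$d\wh\lambda(v,\wh Jv)>0$ for $v\neq0$ and small $\epsilon$.
\end{proof}

So $\wh M$ is again an almost Stein domain, and the construction can be repeated. A
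\emph{framing} $\ff$ is a finite list of pairs $(E,N)$. Its total space $\wh M=M_\ff$ is
obtained from the fibre product of the bundles above, and its fibre $V$ is the product of the
Stiefel manifolds. We write $\ff\ff'$ for the union of two lists. A framing is
\emph{faithful} if the sum of its bundles is faithful; then $M_\ff$ is a manifold. The choices
of metric, connection and $\epsilon$ change $M_\ff$ only by a Liouville deformation.

Let $\tau$ be the vertical tangent bundle of $C$, extended to $\wh M$. It is oriented, and
$T\wh M\cong\pi^*TM\oplus(\tau\otimes\C)$. So a grading of $M$ induces one of $\wh M$. We
use the background bundle
$$\wh\beta:=\pi^*\beta\oplus\tau .$$
A brane $K$ lifts to the brane $\wh K:=K\times_MC$. Condition \eqref{exact} follows from
Lemma \ref{convex}. For the spin structure we use that $\tau\oplus\tau$ is canonically spin.

A \emph{polygon} with boundary on $K_0,\dots,K_m$ is a holomorphic map $u$ to $M$ from a
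disc with $m+1$ boundary punctures, together with a lift of the $i$-th boundary arc to $K_i$.
We require exponential convergence at the punctures, which we call corners. The almost
complex structure may depend on the point of the disc, and the branes may move along the
boundary.

\begin{theorem}\label{lifting}
Let $u$ be a polygon in $M$, and let $z$ be a boundary point or a corner of its domain.
Evaluation at $z$ is a bijection from the polygons in $M_\C$ that lift $u$, with boundary on
the $\wh K_i$, to the fibre of $C$ over $u(z)$. At any lift, the vertical part of the
linearized Cauchy-Riemann operator is surjective, with kernel the tangent space of $V$. In
particular the linearized operators of $u$ and of its lifts have the same cokernel.
\end{theorem}

\begin{proof}
It is enough to treat one pair $(E,N)$. Near each corner $u$ lifts to a chart, so $u^*E$
extends to the closed disc $D$. Trivialize it orthogonally. By exponential convergence the
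connection form $\alpha$ lies in $L^p(D)$ for some $p>2$. It takes values in real skew
matrices.

Let $W$ be the space of $s\in W^{1,p}(D,\C^r)$ that are real on $\partial D$ and satisfy
$\bar\partial s+\alpha^{0,1}s=0$. This problem is a compact perturbation of the one with
$\alpha=0$, so it has index $r$, and $\dim W\geq r$.

If $s,s'\in W$, the function $s^ts'$ is holomorphic, because $\alpha$ is skew. It is real on
$\partial D$, hence constant. If $s(z)=0$ it follows that $s^ts=0$, so $s$ vanishes on all of
$\partial D$. Then $s=0$ by unique continuation \cite[Section 2.3]{MS}. Therefore evaluation
at $z$ is an isomorphism $W\to\R^r$.

Choose a basis $s_1,\dots,s_r$ of $W$ that is orthonormal at $z$. Then
$s_i^ts_j=\delta_{ij}$ on all of $D$. So the $s_i$ form a holomorphic, complex orthonormal
frame of $u^*E\otimes\C$ that is real on the boundary. In this frame a lift of $u$ is a
holomorphic map from $D$ to $\{A^tA=1\}$ with real boundary values. Such maps are exactly the
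constant maps to $V$.

In the same frame, the vertical linearized operator is the standard $\bar\partial$ operator on
$T_AV\otimes\C$ with boundary condition $T_AV$. It is surjective with kernel $T_AV$. On
strip-like ends the frame converges exponentially, so the same holds in spaces with a small
exponential weight, when the limits are allowed to move in $V$. The last assertion follows from
the snake lemma.
\end{proof}

For a faithful framing, the automorphism group of $u$ acts freely on its lifts. The moduli
space in the manifold $\wh M$ is therefore a finite dimensional Borel construction on the
moduli space in $M$.

\begin{lemma}\label{lerayhirsch}
Suppose that the framing consists of one pair $(E,N)$, with $N-r$ odd and larger than
$\dim M+1$. Then there is a subalgebra $\Xi\subset H^*(\wh M;\Q)$ that restricts isomorphically
onto $H^*(V;\Q)$.
\end{lemma}

\begin{proof}
Since $N-r$ is odd, $H^*(V;\Q)$ is an exterior algebra on classes of odd degree, and
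$H_*(SO(N);\Q)\to H_*(V;\Q)$ is onto. Consider the rational homology spectral sequence of $C$
over the classifying space of $M$. The base has no rational homology above degree $\dim M$,
so the bottom row consists of permanent cycles. The group $SO(N)$ acts fibrewise on $C$. Its
homology commutes with the differentials and generates the second page from the bottom row.
Hence the spectral sequence degenerates. Let $\Xi$ be generated by lifts of the exterior
generators.
\end{proof}

\section{Chen-Ruan Floer cohomology}\label{floer}

Suppose first that $M$ is a manifold. Our branes are immersed, but because of \eqref{exact}
their Floer theory is the classical one; compare \cite{AB,Gao}. We recall why. Fredholm theory,
transversality, gluing and orientations depend only on the lifted boundary condition. The
energy identity and the maximum principle depend only on \eqref{exact}. For compactness,
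consider a holomorphic half-plane $u$ of finite energy with lifted boundary. There are
semicircles of radius $R_n\to\infty$ whose images have length tending to zero. By Stokes'
theorem the energy of $u$ is
$$\lim_n\big(\kappa(u(R_n))-\kappa(u(-R_n))\big)=0,$$
since $\kappa$ is a function on $M$. Planes are excluded in the same way. So there is no
bubbling, gradients are bounded, and boundary lifts converge along with the curves.

For branes that are disjoint along $\partial M$ we thus have groups $HF^*(K_0,K_1)$ and
triangle products. We use only perturbations that are close to $J$. For $J$ itself the maximum
principle for $\phi$ confines the polygons to a compact subset of the interior. By compactness
this persists for nearby structures, however they behave near $\partial M$. In particular the
lift to $\wh M$ of such a perturbation is admissible.

Let $K^a$ be the image of $K$ under the time $a$ flow of a Hamiltonian $h\geq0$ that equals the
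radial coordinate near $\partial M$. For $a>b$, discs with one corner and moving boundary define
a continuation element in $HF^0(K^a,K^b)$. Wrapped Floer cohomology is
$$HW^*(K_0,K_1)=\varinjlim_a HF^*(K_0^a,K_1).$$
Its composition is determined by the triangle products and the continuation elements
\cite[Section 3]{GPS}.

Wrapping commutes with lifting, also when $M$ is an orbifold. Indeed $C$ is coisotropic with
reduction $M$, and $\wh\lambda|_C=\pi^*\lambda$. So the Liouville field of $\wh M$ is tangent
to $C$ and covers that of $M$, and the radial coordinates agree along $C$. Extend $h\circ\pi$
from $C$ to a Hamiltonian on $\wh M$ that equals the radial coordinate near the boundary. Its
flow takes $\wh K$ to the lift of $K^a$.

\begin{prop}\label{serre}
Let $M$ be a manifold with a framing whose fibre is $V$. There is a spectral sequence
$$E_2^{p,q}=HF^p(K_0,K_1;H^q(V))\ \Longrightarrow\ HF^{p+q}(\wh K_0,\wh K_1).$$
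Its edge map $e\colon HF^*(K_0,K_1)\to HF^*(\wh K_0,\wh K_1)$ preserves products, continuation
elements and the action of $H^*(M)$. The edge map of $\ff\ff'$ is the composite of those of
$\ff$ and $\ff'$.

If $\Xi\subset H^*(\wh M;\Q)$ restricts isomorphically onto $H^*(V;\Q)$, then
$\xi\otimes x\mapsto\xi\cdot e(x)$ is an isomorphism
$$\Xi\otimes HF^*(K_0,K_1;\Q)\longrightarrow HF^*(\wh K_0,\wh K_1;\Q).$$
\end{prop}

\begin{proof}
Make the branes transverse and choose regular data on $M$. Then $\wh K_0$ and $\wh K_1$ meet
cleanly, in one copy $V_x$ of $V$ for each intersection point $x$. By Theorem \ref{lifting} the
lifted data are regular. Each lifted moduli space is a $V$-bundle over the one in $M$, and
evaluation at any corner $x$ maps each fibre diffeomorphically onto $V_x$. These
diffeomorphisms are given by the connected structure group, so they are homotopic to the
identity.

We may therefore use the Morse-Bott complex \cite{FOOO,Sch}. Choose on each $V_x$ a Morse
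function with a single local minimum $m_x$. The generators are the pairs $(x,c)$ with $c$ a
critical point, and their degree is $|x|+\operatorname{ind}c$. Filter the complex by $|x|$.
By regularity every nonconstant strip in $M$ raises $|x|$. So $E_1=\bigoplus_xH^*(V_x)$, and
$d_1$ counts the lifts of rigid strips.

The signs of these counts are the signs in $M$. To see this, split the determinant line into
that of $u$ and that of the vertical problem. Deform the connection on $u^*E$ to a trivial
one. Theorem \ref{lifting} holds throughout the deformation, and at the end the lifts are
constant. For a constant lift the spin structure on $\tau\oplus\tau$ is the trivial one, and
the vertical determinant is $\det T_AV$ with its given orientation. This proves the formula for
$E_2$.

The edge map is $x\mapsto(x,m_x)$. Consider a regular moduli problem in $M$ that defines a
product, a continuation element, a comparison map for two choices of data, or the action of a
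class in $H^*(M)$. Apply the lifted operation to generators of the form $(x,m_x)$. A
contribution to $(y,c)$ projects to a possibly broken curve in $M$ of total index
$-\operatorname{ind}c$. By regularity $c=m_y$, and the curve is rigid and unbroken. It has
exactly one lift whose output is $m_y$. For generic Morse functions, the inputs of this lift
lie in the open dense cells of the $m_x$. So the lifted operation restricts to the original
one. This proves that $e$ is well defined and preserves the stated structures.

In any sufficiently small perturbation, the bottom row is spanned by the generators whose
degree equals that of the point $x$ below them. Comparison maps between small perturbations
preserve the filtration and do not mix different $x$ of the same degree, since in the limit
they are carried by broken strips in $M$. So they preserve the bottom row. For $\ff\ff'$, both
the edge map and the composite of the two edge maps are its inclusion.

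Finally, $H^*(\wh M)$ acts compatibly with the filtration, and on $E_1$ it acts by restriction
to $V_x$ and cup product. So the last map in the statement is an isomorphism on $E_1$.
\end{proof}

Now let $M$ be an orbifold, and fix branes $K_0,K_1$ that are disjoint along $\partial M$. For
a faithful framing $\ff$, write $HF^*_\ff$ for the Floer cohomology of their lifts to the
manifold $M_\ff$. Two faithful framings give edge maps
\begin{equation}\label{zigzag}
HF^j_\ff\longrightarrow HF^j_{\ff\ff'}\longleftarrow HF^j_{\ff'} .
\end{equation}
Let $j_0$ be the lowest degree in which $HF^*_\ff$ is nonzero for some coefficient module. By
the spectral sequence $j_0$ is the same for $\ff$, $\ff\ff'$ and $\ff'$. The spectral sequence
also shows that the left map in \eqref{zigzag} is an isomorphism once the fibre of $\ff'$ is
$(j-j_0)$-connected. The same holds for the right map and $\ff$. These isomorphisms are
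compatible for three framings, by Proposition \ref{serre}.

\begin{definition}\label{stable}
The group $HF^j(K_0,K_1)$ is the common value of $HF^j_\ff$ over faithful framings with
sufficiently highly connected fibre. We put
$HW^*(K_0,K_1):=\varinjlim_aHF^*(K_0^a,K_1)$.
\end{definition}

These groups inherit triangle products and continuation elements. They also inherit wrapped
composition. To compose $x\in HF^*(K_0^a,K_1)$ with $y\in HF^*(K_1^b,K_2)$, one represents $x$
in $HF^*(K_0^{a'},K_1^b)$ for some $a'>a+b$, and multiplies by $y$. The slopes needed for this,
and for proving independence of choices, do not depend on the framing. So $HW^*(K,K)$ is a
unital graded algebra. For \emph{every} faithful framing, \eqref{zigzag} gives a homomorphism
$e\colon HW^*(K,K)\to HW^*(\wh K,\wh K)$.

\begin{cor}\label{splitting}
For a faithful framing as in Lemma \ref{lerayhirsch} there is an isomorphism of graded algebras
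$$\Xi\otimes HW^*(K,K;\Q)\cong HW^*(\wh K,\wh K;\Q).$$
\end{cor}

\begin{proof}
Call the framing $\ff$. The action of $H^*(M_\ff)$ is graded central, so
$\xi\otimes x\mapsto\xi\cdot e(x)$ is a homomorphism of algebras. Fix a slope and a degree $j$.
Choose $\ff'$ so highly connected that $HF^i_{\ff'}$ is the stable group, and
$HF^i_\ff\to HF^i_{\ff\ff'}$ is an isomorphism, for all $i\leq j$. This last map is
$\Xi$-linear. Now apply the last part of Proposition \ref{serre} to the manifold $M_{\ff'}$
with the framing $\ff$, and pass to the limit over slopes.
\end{proof}

Let $X=(X,J,\phi)$ be a graded almost Stein orbifold with background bundle $b$. Put
$X^-=(X,-J,\phi)$, and consider
$$M=X^-\times X,\qquad \beta=p_1^*TX\oplus p_1^*b\oplus p_2^*b .$$
The diagonal $\Delta\colon X\to M$ is a proper representable immersion, and $\lambda$ vanishes
on it. The bundle $TX\oplus\Delta^*\beta$ is the double of $TX\oplus b$, so it is canonically
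spin. Thus $\Delta$ is a brane.

\begin{definition}\label{CRFloer}
The \emph{Chen-Ruan Floer cohomology} of $X$ is $HF^*_\CR(X):=HW^*(\Delta,\Delta)$.
\end{definition}

This is the usual Lagrangian formulation of Hamiltonian Floer theory. The graph of a
Hamiltonian diffeomorphism $\psi$ meets $\Delta$ in the pairs consisting of a point $x$ and an
arrow $\psi(x)\to x$. These are the periodic orbits in the loop orbifold, twisted ones included.
Strips and triangles unfold to Floer cylinders and pairs of pants in $X$.

For $\psi=\mathrm{id}$ the intersection is the inertia orbifold $\Lambda X$. The constant
triangles unfold to the constant orbifold spheres with three marked points, whose cokernels form
the obstruction bundle of Chen and Ruan. By Theorem \ref{lifting} the same bundle appears in the
manifold $\wh M$. This explains the name; we will not use it.

\begin{proof}[Proof of Theorem \ref{Construction}]
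The description of the moduli spaces is Theorem \ref{lifting}. If $X$ is a manifold, the empty
framing is faithful. By Proposition \ref{serre} we then recover the ordinary wrapped cohomology
of the diagonal, which is symplectic cohomology \cite{Gan,Gao}.

Let $X=[\widetilde X/G]$ and $\widetilde M=\widetilde X^-\times\widetilde X$. Take for $E$ the flat
bundle of a faithful oriented representation of $G\times G$. Then $\wh M$ is the quotient of the
framed manifold $\widetilde M_\ff$ by a free action of $G\times G$. The preimage of $\wh\Delta$
is the lift of the union of the graphs $\Gamma_g$ of the elements of $G$. For invariant data, the
rational Floer complex in $\wh M$ is the invariant part of the complex in $\widetilde M_\ff$. The
edge map for $\widetilde M$ is equivariant by naturality. It is an isomorphism in any given
degree and slope once $N$ is large. Hence, as algebras,
$$HF^*_\CR(X;\Q)\cong\Big(\bigoplus_{g,g'}HW^*(\Gamma_g,\Gamma_{g'})\Big)^{G\times G}
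\cong\Big(\bigoplus_{g}HW^*(\Gamma_g,\Gamma_1)\Big)^{G}.$$
The summands on the right are the twisted symplectic cohomologies of $\widetilde X$.
\end{proof}

\section{Conormal immersions}

From now on coefficients are rational. Let $Q$ be a closed connected oriented manifold. Give
$T^*Q$ its standard grading and a background bundle with class $w_2(Q)$.

\begin{theorem}[Abouzaid \cite{Ab10,Ab11,Ab12}]\label{abouzaid}
There is a cohomologically fully faithful $A_\infty$ functor $\FF_Q$ from the wrapped Fukaya
category of $T^*Q$ to $\Loc(Q)$. Up to shift, it takes $T_q^*Q$ to $q_!\Q$. It takes a brane $L$
transverse to $Q$ to a twisted complex on the objects $q_!\Q$, for $q\in L\cap Q$. The
differential is given by the fundamental chains of the compactified moduli spaces of strips
between $Q$ and $L$, evaluated as paths in $Q$.
\end{theorem}

The theorem is stated in these references for embedded Lagrangians. It holds for our branes for
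the following reason. Its proof shows that $\FF_Q$ is fully faithful on a fibre, and that the
open-closed map of a fibre hits the unit. Neither statement involves any other object. Another
object enters only as a boundary condition, for the discs that define the category and $\FF_Q$,
and for the annuli in the generation criterion of \cite{Ab10}. The properties needed for these
curves are the ones checked at the start of Section \ref{floer}.

\begin{prop}\label{conormal}
Let $f\colon R\to Q$ be an immersion of a closed connected oriented manifold, of codimension
$c\geq2$. Let $L\to T^*Q$ be its conormal bundle, with any brane structure. Then, up to shift,
$\FF_Q(L)\simeq f_!\chi$ for a rank one local system $\chi$ on $R$.
\end{prop}

\begin{proof}
Let $\nu$ be the normal bundle of $f$. Let $U\subset\nu$ be a small disc bundle, with a local
diffeomorphism $j\colon U\to Q$ extending $f$. Let $S$ be the sphere bundle of $\nu\oplus\R$, and
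let $i\colon U\to S$ be the inclusion. Then $S$ is closed and oriented, and $R$ is embedded in it.
Let $L'\subset T^*S$ be the conormal bundle of $R$, with the brane structure of $L$.

Choose a function $h$ on $Q$ such that $h\circ f$ is Morse. Move $L$ by a compactly supported
Hamiltonian isotopy that is translation by $\delta\,dh$ near the zero section. The new brane meets
$Q$ transversely, at the critical points of $h\circ f$. Strips between these points have energy
$O(\delta)$. By the mean value inequality their gradients tend to zero uniformly with $\delta$.

For small $\delta$, each segment $u(s,\cdot)$ of such a strip is therefore short. It starts on
$Q$, so its lifted endpoint in $L$ is close to $R$. Hence the segment has a preferred lift to
$T^*U$, and so does the whole strip.

Pull back all the data to $T^*U$, and extend them to $T^*S$ from a neighbourhood of $R$. By the same
estimate the strips between $S$ and $L'$ stay near $R$. The two sets of oriented moduli spaces thus
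coincide. They define a twisted complex $\MM\in\Loc(U)$ with
$$\FF_Q(L)\simeq j_!\MM,\qquad \FF_S(L')\simeq i_!\MM .$$
It remains to prove that the stalks of $\MM$ have one-dimensional cohomology.

The homotopy fibre of $i$ is $\Omega S^c$. Its map to $U$ is null-homotopic, because $i$ has a left
homotopy inverse. By Theorem \ref{abouzaid} for $S$, we get, up to shift,
\begin{equation}\label{stalk}
HW^*(T_x^*S,L')\cong H^*(\MM_y)\otimes H_{-*}(\Omega S^c)
\end{equation}
for $x\in S$ and $y\in U$.

Give $S$ a connection metric with round fibres, and take $x$ away from the poles. The geodesics from
$x$ that meet $R$ orthogonally run along one great circle in the fibre of $x$. They are
nondegenerate, and there is exactly one of each Morse index $0,\,c-1,\,2(c-1),\dots$. They generate
the complex on the left of \eqref{stalk}, with degree minus the Morse index up to a shift \cite{APS}.

So the left side has dimension at most one in each degree, and its degrees lie in one residue class
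modulo $c-1$. The homology of $\Omega S^c$ has dimension one in each nonnegative degree divisible by
$c-1$. Two independent classes in $H^*(\MM_y)$ would then give dimension at least two in some degree.
Hence $\dim H^*(\MM_y)\leq1$.

Finally, $L'$ meets $S$ cleanly along $R$. By Po\'zniak's theorem \cite{Poz,Sch}, $HW^*(S,L')$ is a
shift of the cohomology of $R$ with coefficients in a local system of signs. Since
$\pi_1S=\pi_1R$, we can make this system trivial by changing the brane structure of $S$. So $L'$ is a
nonzero object, and $\MM\neq0$.
\end{proof}

\section{The cotangent orbifold}

Let $\GG$ be as in Section \ref{string}, with $d\geq2$, and let $X=T^*\GG$. We grade $X$ by the
complexified volume form of $\GG$ and take the background bundle $b=T\GG$. Changing the sign of the
first covector identifies $M=X^-\times X$ with $T^*(\GG\times\GG)$.

Choose a faithful framing as in Lemma \ref{lerayhirsch}, pulled back from $\GG\times\GG$. Let $Q$ be
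the part of $C$ over the zero section, and put
$$R:=\GG\times_{\GG\times\GG}Q .$$
Both $Q$ and $R$ are closed connected oriented manifolds. The projection $f\colon R\to Q$ is an
immersion of codimension $d$.

\begin{lemma}\label{model}
The completion of $\wh M$ is isomorphic to $T^*Q$, preserving the Liouville forms. The isomorphism
takes $\wh\Delta$ to the conormal bundle of $f$. The grading becomes the standard one, and
$w_2(\wh\beta)=w_2(Q)$.
\end{lemma}

\begin{proof}
By Lemma \ref{convex} the critical set of $\Phi$ is $Q$, and its dimension is half that of $\wh M$.
So $\wh\lambda$ and the Liouville field $\wh Z$ vanish exactly at the points of $Q$, and $Q$ is
Lagrangian. Since $d\Phi(\wh Z)>0$ elsewhere, the backward flow brings every point into any given
neighbourhood of $Q$.

Let $T$ be the linearization of $\wh Z$ at a point of $Q$. It vanishes on $TQ$ and satisfies
$\wh\omega(Tv,w)+\wh\omega(v,Tw)=\wh\omega(v,w)$. Taking $w\in TQ$ shows that $Tv\equiv v$ modulo
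$TQ$. Such a vector field is the Euler field in a suitable tubular neighbourhood of $Q$ \cite{BLM}.
The flow extends this neighbourhood to a diffeomorphism from the normal bundle of $Q$ onto the
completion.

In bundle coordinates $(q,v)$, the form $\wh\lambda$ is homogeneous of degree one and vanishes on the
Euler field. So it equals $\sum a_{ij}(q)\,v_i\,dq_j$. The matrix $a$ is invertible because
$d\wh\lambda$ is symplectic. This identifies the completion with $T^*Q$.

The form $\wh\lambda$ vanishes on $\wh\Delta$. Hence $\wh Z$ is tangent to this immersion, and its zero
set there is $R$. Near a point of $R$, a branch of $\wh\Delta$ is a smooth submanifold invariant under
fibrewise contraction. It is therefore a neighbourhood of the zero section in a vector bundle over the
corresponding branch of $R$. As $\wh\lambda$ vanishes on it, this bundle lies in the conormal bundle,
and they have the same rank. Flowing forward identifies the completion of $\wh\Delta$ with the
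conormal bundle of $f$.

The last assertions can be checked on $Q$. There $TQ=T(\GG\times\GG)\oplus\tau$, and the grading is
the complexified volume form. Also $\wh\beta=TQ\oplus p_1^*TX$, and $TX$ is the double of $T\GG$, so
it is spin.
\end{proof}

\begin{lemma}\label{framed}
There is an isomorphism of graded algebras $HW^*(\wh\Delta,\wh\Delta)\cong\Xi\otimes\HH^*$.
\end{lemma}

\begin{proof}
By Lemma \ref{model}, Theorem \ref{abouzaid} and Proposition \ref{conormal}, the left side is
$\End^*(f_!\chi)$ for a rank one local system $\chi$ on $R$.

Let $\varpi\colon Q\to B\times B$ be the projection. Its homotopy fibre is $V$, and $f$ is the
homotopy pullback of the diagonal along $\varpi$. Since $V$ is simply connected, $\chi$ is pulled back
from $B$. It therefore extends to $Q$, through the first projection of $B\times B$. Tensoring with this
extension is an autoequivalence of $\Loc(Q)$. Hence
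$$\End^*(f_!\chi)\cong\End^*(f_!\Q)\cong\End^*(\varpi^*\DD),$$
the second isomorphism being base change.

The algebra $\Xi\subset H^*(Q)$ acts centrally, so we have a homomorphism of algebras
\begin{equation}\label{lh}
\Xi\otimes\End^*(\DD)\longrightarrow\End^*(\varpi^*\DD).
\end{equation}
Let $\varpi_*$ be the right adjoint of $\varpi^*$. The classes in $\Xi$ define a map
$\Xi\otimes\DD\to\varpi_*\varpi^*\DD$. On stalks it is the K\"unneth isomorphism for the closed
manifold $V$, so it is an equivalence. Applying $\Hom(\DD,-)$ shows that \eqref{lh} is an isomorphism.

Now use Lemma \ref{hochschild}. Conventions for the order of composition play no role, because the
resulting algebra is graded commutative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We may assume that $\GG$ is connected. Corollary \ref{splitting} and Lemma \ref{framed} give an
isomorphism of unital graded algebras
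\begin{equation}\label{final}
\Xi\otimes HF^*_\CR(T^*\GG)\cong\Xi\otimes\HH^* .
\end{equation}
The top degree of $\Xi$ is $\dim V$. By \eqref{vanish} the right side vanishes in degrees above
$d+\dim V$. It follows that $HF^j_\CR(T^*\GG)=0$ for $j>d$.

All positive degrees occurring in $\Xi$ are at least $N-r>d$. So on each side of \eqref{final}, the
ideal generated by the elements of degree greater than $d$ is the ideal generated by $\Xi^{>0}$. The
isomorphism preserves this ideal. Dividing by it gives $HF^*_\CR(T^*\GG)\cong\HH^*$.
\end{proof}

\section{Final remarks}

The symmetric product of a closed complex manifold is an oriented orbifold. Theorem \ref{Main} thus
contains the conjecture from which we started.

\begin{cor}
For a closed complex manifold $Y$ of dimension $m\geq1$ there is an isomorphism of algebras
$$HF^*_\CR(T^*[Y^n/S_n];\Q)\cong H_{2mn-*}(\Loop[Y^n/S_n];\Q).$$
\end{cor}

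By the last part of Theorem \ref{Construction}, the left side can be computed from the twisted
symplectic cohomologies of $T^*Y^n$.

There is also a dynamical consequence, in whose statement Floer theory does not appear.

\begin{cor}
Let $\GG$ be a closed connected oriented orbifold of dimension at least two. Suppose that
$H_*(\Loop\GG;\Q)$ is infinite dimensional, or that the orbifold fundamental group is finite. Then every
fibrewise starshaped hypersurface in $T^*\GG$ carries a closed characteristic.
\end{cor}

\begin{proof}
If the fundamental group is finite, pass to the universal cover. Its classifying space is simply
connected, has finite dimensional rational homology, and is not rationally acyclic. So its free loop
space has infinite dimensional rational homology \cite{VS}. We may therefore make the first assumption.

Write the hypersurface as $\{H=1\}$, with $H$ positive and homogeneous of degree two away from the zero
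section. On $X^-\times X$ minus the zero section, choose a smooth positive function, homogeneous of
degree two, that equals $H_1+H_2$ near the cone $\{H_1=H_2\}$. Pull it back to the completion of $C$,
and extend it to a positive homogeneous function on $T^*Q\setminus Q$. The flow of the extension
preserves $C$ and covers the flow below. So every Reeb chord of $\wh\Delta$ for the corresponding contact
form projects to a closed orbit of $H$.

If $H$ had no closed orbit, $HW^*(\wh\Delta,\wh\Delta)$ would be finite dimensional. This contradicts
Lemma \ref{framed}.
\end{proof}

\begin{example}
Let $\GG$ be a weighted projective space of complex dimension $n\geq1$. Its classifying space is simply
connected. So if $\GG$ has singular points it is not a global quotient, and the methods for global
quotients do not apply.

The algebra $\End^*(\DD)$ is the Hochschild cohomology of $C_{-*}(\Omega B;\Q)$. It depends only on the
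rational homotopy type of $B$, which is that of $\C P^n$. By \cite{CJY} we obtain, for all weights,
$$HF^*_\CR(T^*\GG;\Q)\cong\Q[c,u]\otimes\Lambda[w]\,/\,(c^{n+1},\,wc^n,\,uc^n),$$
with $|c|=2$, $|w|=1$ and $|u|=-2n$. Thus the Floer cohomology does not depend on the weights, although
the Chen-Ruan cohomology does.
\end{example}

\begin{example}
Let $X=[\mathrm{pt}/G]$. Then $\wh\Delta$ is a covering of the zero section in a cotangent bundle. Its
self-intersection is the union of the manifolds $V/Z(g)$ over the conjugacy classes of $G$. Letting the
connectivity of $V$ grow gives, additively,
$$HF^*_\CR(X;\Z)\cong\bigoplus_{(g)}H^*(BZ(g);\Z)=H^*(\LL BG;\Z).$$
Over $\Q$ this agrees with the loop homology. For nontrivial $G$ it has torsion in positive degrees, where
$H_{-*}(\LL BG;\Z)$ vanishes. This explains the rational coefficients in Theorem \ref{Main}.
\end{example}

The last example suggests an integral statement, which we leave as a conjecture. There should be a norm
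map
$$H_{d-*}(\Loop\GG;\Z)\longrightarrow HF^*_\CR(T^*\GG;\Z)$$
whose cone is a Tate construction supported on the loops with nontrivial automorphisms. We also expect
that the isomorphism of Theorem \ref{Main} can be chosen to preserve BV operators. Our construction cuts
the Floer cylinder open, and so it does not see the circle action.

\end{document}
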